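# The orbit method for quantum groups, quantum Schubert cells and quantum flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected complex semisimple group and let $q$ not be a root of unity. We construct a linear isomorphism $\mathbb C[G]\to R_q[G]$ that carries the Poisson prime ideals exactly onto the prime ideals. Hence the primitive spectrum of $R_q[G]$ is homeomorphic to the space of symplectic leaves of $G$. We prove the same correspondence of ideals for all quantum Schubert cells, including quantum matrices, and all quantum partial flag varieties. We also prove the Brown–Goodearl conjecture for these algebras, determine all inclusions between primes of $R_q[G]$, and prove Yakimov's conjecture on the poset of torus-invariant primes of quantum partial flag varieties.

## 1. Introduction

We work over $\mathbb C$. Let $B,B_-$ be opposite Borel subgroups of $G$ and put $T=B\cap B_-$. Let $W$, $P$, $Q$ be the Weyl group, weight lattice and root lattice. We consider three families of algebras $A_q$, with semiclassical limits $A_1$ carrying the standard Poisson bracket.

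* **(G)** The quantized coordinate ring $R_q[G]$, with $A_1=\mathbb C[G]$.
* **(S)** The quantum Schubert cell algebra $U_q[w]$, $w\in W$, with $A_1=\mathbb C[BwB/B]$. Quantum $m\times n$ matrices are a special case.
* **(F)** The quantum partial flag variety $R_q[G/P_I]$, with $A_1$ the multihomogeneous coordinate ring of $G/P_I$.

### Previous results

Hodges–Levasseur, Joseph and Hodges–Levasseur–Toro [HL, J, HLT] divided $\operatorname{Spec}R_q[G]$ into strata indexed by $W\times W$, and matched primitive ideals with symplectic leaves. Yakimov [Y3] determined the strata exactly and made the bijection torus-equivariant. The torus-invariant primes in (S) and (F) were described in [Go, Y2, Y1].

The remaining problem is how the strata are glued together. There are three conjectures.

1. The quantum and Poisson spectra are homeomorphic. This is the Hodges–Levasseur orbit method, as formulated by Goodearl [G2] and Yakimov [Y3]. It was known for quantum affine spaces and toric varieties [GL], for $SL_2$ and $GL_2$ [G2], and for $SL_3$ [Fr].
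2. Brown and Goodearl [BG2, Conjecture 3.11] conjectured that the gluing is governed by certain central subalgebras. They verified this for $GL_2$, $SL_3$ and $2\times2$ matrices. Fryer and Yakimov [FY] constructed the relevant Ore sets for (G) and (S).
3. Yakimov [Y1, Conjectures 1.2 and 3.13] conjectured a description of the inclusions between torus-invariant primes in (F). It was known for full flag varieties [Go], and the Grassmannian case is treated in [LLN].

A proof of the first conjecture for (G) was announced in arXiv:1107.2760, but the later literature, including [Fr, FY], treats it as open. The analogue for the $C^*$-algebras of compact quantum groups is due to Neshveyev and Tuset [NT].

### New results

**Theorem A.** *In each of the cases (G), (S), (F) there is a torus-equivariant linear isomorphism $\Phi:A_1\to A_q$ such that $J\mapsto\Phi(J)$ is a homeomorphism from the Poisson prime spectrum of $A_1$ onto $\operatorname{Spec}A_q$. It maps the Poisson primitive ideals onto the primitive ideals.*

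*In particular, $\operatorname{Prim}R_q[G]$ is $T\times T$-equivariantly homeomorphic to the space of symplectic leaves of $G$ with the quotient Zariski topology.*

An equivariant bijection of this kind depends on a base point in each stratum. Ours come from the canonical basis, and we do not compare them with the normalization in [Y3].

For $\sigma=(y,w)\in W\times W$, let $\operatorname{supp}\sigma$ be the set of $i$ such that $s_i$ occurs in a reduced word for $y$ or $w$. Put
$$L_\sigma=\{\ell\in P:\ y\ell=w\ell,\ \ \langle\ell,\alpha_i^\vee\rangle\in2\mathbb Z\text{ for }i\in\operatorname{supp}\sigma\}.$$
By [Y3], the primes $J_\sigma(\mathfrak p)$ in the stratum $\sigma$ of $R_q[G]$ are indexed by the primes $\mathfrak p$ of the group algebra $\mathbb C[L_\sigma]=\bigoplus\mathbb Cz^\ell$. We fix this indexing in §4.

For $\tau=(y',w')\le\sigma$ in the Bruhat order, let $M_{\sigma\tau}$ be the monoid of those $\ell\in L_\sigma$ such that, for all positive roots $\gamma$,
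$$\langle\ell,\gamma^\vee\rangle\ge0\ \text{ if }w'\le ws_\gamma\lessdot w,\qquad \langle\ell,\gamma^\vee\rangle\le0\ \text{ if }y'\le ys_\gamma\lessdot y.$$
Here $\lessdot$ is the covering relation.

**Theorem B.** *The Brown–Goodearl conjecture holds in the cases (G), (S), (F). In case (G) it takes the following explicit form.*

*We have $M_{\sigma\tau}\cap-M_{\sigma\tau}\subseteq L_\tau$. Define $f:\mathbb C[M_{\sigma\tau}]\to\mathbb C[L_\tau]$ by $f(z^\ell)=z^\ell$ if $-\ell\in M_{\sigma\tau}$, and $f(z^\ell)=0$ otherwise. Then*
$$J_\sigma(\mathfrak p)\subseteq J_\tau(\mathfrak p')\iff\tau\le\sigma\ \text{ and }\ f\big(\mathfrak p\cap\mathbb C[M_{\sigma\tau}]\big)\subseteq\mathfrak p'.$$

Primitive ideals correspond to characters $t$ of $L_\sigma$ and $t'$ of $L_\tau$. For them the condition says that $\tau\le\sigma$, that $M_{\sigma\tau}$ is a group, and that $t=t'$ on this group.

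**Theorem C.** *Conjectures 1.2 and 3.13 of [Y1] hold. That is, let $w,w'\in W^I$ be minimal coset representatives, $u\le w$ and $u'\le w'$. The torus-invariant primes of $R_q[G/P_I]$ satisfy*
$$\mathcal I^I_{w,u}\subseteq\mathcal I^I_{w',u'}\iff w\ge w'z\text{ and }u\le u'z\text{ for some }z\in W_I.$$
*The same holds for the ideals $\mathcal I^\lambda_{w,u}$ of the singly graded coordinate rings.*

The map $\Phi$ matches the dual canonical bases of $A_1$ and $A_q$, up to explicit powers of $q$. We show that this basis passes to the localization attached to each stratum, and that the centre of the localization is spanned by elements that permute the basis. Each prime ideal then has a description that does not involve $q$.

## 2. Based algebras

Let $\Lambda=\mathbb Z[v^{\pm1}]$, and normalize the form on $P$ so that short roots have square length 2. All algebras below are graded by
$$\{(\beta,\delta)\in P\times P:\ \delta-\beta\in Q\}.$$
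For $x,x'$ of degrees $(\beta,\delta)$ and $(\beta',\delta')$, put
$$\kappa(x,x')=(\delta,\delta')-(\beta,\beta').$$
This is an integer, and $\kappa(x,x)$ is even. We write $x\doteq x'$ if $x\in v^{\mathbb Z}x'$.

A **based algebra** is a graded $\Lambda$-algebra $\mathbf A$ with a countable homogeneous basis $\mathcal B\ni1$, such that the additive map $\overline{v^kb}=v^{-k}b$ $(b\in\mathcal B)$ satisfies
$$\overline{xx'}=v^{\kappa(x,x')}\,\overline{x'}\,\overline{x}.\tag{1}$$

From now on, a **parameter** is a number $q\in\mathbb C^\times$ that is either $1$ or not a root of unity. Let $A_q$ be the $\mathbb C$-algebra obtained by putting $v=q$. By (1), $A_1$ is commutative. It has the Poisson bracket induced by $(xx'-x'x)/(v-1)$. In statements about all parameters, the words *ideal*, *prime* and *centre* have their Poisson meaning when $q=1$.

A submodule is **based** if it is spanned by basis elements. A linear map is **based** if it sends each basis element to a basis element or to $0$, and no two have the same nonzero image. We often use the following observation:

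> Inclusions of based submodules, and exactness of sequences of based maps, can be checked at $q=1$.

Call $e\in\mathcal B$ a **left factor** if $e\mathcal B\subseteq\mathcal B$, and $c\in\mathcal B$ a **right factor** if $\mathcal Bc\subseteq\mathcal B$. Applying (1) to $eb$ and $bc$ gives, for homogeneous $x$,
$$ex=v^{\kappa(e,x)}xe,\qquad xc=v^{\kappa(c,x)}cx.\tag{2}$$

Suppose that $A_1$ is a domain. Invert a commutative monoid of left factors and a commutative monoid of right factors. The result is the directed union of the modules $e^{-1}\mathbf Ac^{-1}$, so the elements $e^{-1}bc^{-1}$ form a basis. It is again a based algebra. Indeed, $x\mapsto v^{-\kappa(x,x)/2}\bar x$ is a ring anti-automorphism, so it extends to the localization. By (2), the resulting bar map fixes the new basis.

Call $r\in\mathcal B$ **frozen** if $r\mathcal B\subseteq v^{\mathbb Z}\mathcal B$. By (2), left and right factors are frozen.

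The next lemma is standard; compare [BG1, §II.3] and [G1].

**Lemma 1.** *Suppose that $A_q$ is a noetherian domain whose only graded ideals are $0$ and $A_q$. Let $Z$ be its centre. Then nonzero homogeneous elements of $Z$ are units, and any two of the same degree are proportional. The map $\mathfrak p\mapsto\mathfrak pA_q$ is a bijection from $\operatorname{Spec}Z$ to the primes of $A_q$.*

*Proof.* The first claim is clear. The degree zero part of $Z$ is therefore a field of countable dimension over $\mathbb C$, so it equals $\mathbb C$. This gives the second claim.

Let $x\neq0$ lie in an ideal $J$. By the support of an element we mean the set of degrees of its components. Among the nonzero elements of $J$ whose support lies in a translate of that of $x$, choose $z$ with the fewest components. Any component of $z$ generates the unit ideal. After applying a homogeneous combination of multiplications (and brackets, if $q=1$), we may assume that this component is $1$. By minimality, $z$ is then central.

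Subtracting from $x$ the product of $z$ with a suitable component of $x$ shrinks the support of $x$. Hence $J=(J\cap Z)A_q$. Since $A_q$ is free over $Z$, extension of ideals is a bijection that preserves products. It therefore preserves primes. ∎

Fix $q^{1/2}$. For any based algebra, define
$$\Phi:A_1\to A_q,\qquad\Phi(b)=q^{-\kappa(b,b)/4}\,b\quad(b\in\mathcal B).$$

**Proposition 2.** *Let $\pi_\sigma:\mathbf A\to\mathbf A^\sigma$ be a finite family of based, degree-preserving homomorphisms of based algebras. Suppose that for every parameter $q$:*

* **(P1)** *the primes of $A_q$ are exactly the preimages of the primes of the algebras $A^\sigma_q$;*
* **(P2)** *each $A_q^\sigma$ satisfies the hypothesis of Lemma 1;*
* **(P3)** *the centre $Z_q^\sigma$ of $A_q^\sigma$ is spanned by the central frozen elements of $\mathbf A^\sigma$.*

*Then $J\mapsto\Phi(J)$ is a homeomorphism from the Poisson prime spectrum of $A_1$ onto $\operatorname{Spec}A_q$.*

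*Proof.* Let $z\in\mathbf A^\sigma$ be central and frozen. For a basis element $b$, write $zb=v^kb'$ with $b'$ in the basis. Applying (1) gives $v^{\kappa(z,b)+k}b'=v^{-k}b'$, so
$$zb=v^{-\kappa(z,b)/2}\,b'.\tag{3}$$
Since $\kappa(b',b')=\kappa(z,z)+2\kappa(z,b)+\kappa(b,b)$, we get $\Phi(z)\Phi(b)=\Phi(b')$. By (P3),
$$\Phi(zx)=\Phi(z)\Phi(x)\qquad(z\in Z_1^\sigma,\ x\in A_1^\sigma),$$
and $\Phi$ restricts to an algebra isomorphism $Z_1^\sigma\to Z_q^\sigma$. Thus $\Phi(\mathfrak pA_1^\sigma)=\Phi(\mathfrak p)A_q^\sigma$.

The map $\Phi$ commutes with each $\pi_\sigma$. So (P1) and Lemma 1 show that it induces a bijection on primes. It preserves inclusions and intersections, hence closures in both spectra. ∎

## 3. The dual canonical basis

Let $U$ be the quantized enveloping algebra of $\operatorname{Lie}G$, with
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.$$
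We use Lusztig's $\Lambda$-forms of $U^\pm$ and of all modules.

For $\xi\in P$, let $V(\xi)$ be the simple module with extremal weight $\xi$, with its canonical basis. Let $\eta_\xi$ be the basis vector of weight $\xi$, and put $V^\pm(\xi)=U^\pm\eta_\xi$. In this section $\lambda,\mu,\nu$ are dominant. We use four known facts.

**(C1)** [L1, §27.3] Tensor products of these modules have canonical bases and bar involutions, compatibly with associativity. The involution on $M\otimes N$ is $\Psi(m\otimes n)=\Theta(\bar m\otimes\bar n)$, where $\Theta=1+\sum_{\gamma>0}\Theta_\gamma$ and $\Theta_\gamma\in U^-_{-\gamma}\otimes U^+_\gamma$. For basis vectors $m,n$, the basis vector $m\diamond n$ is the unique $\Psi$-invariant element that differs from $m\otimes n$ by a $v^{-1}\mathbb Z[v^{-1}]$-combination of tensors of basis vectors.

**(C2)** [L1, 27.1.7] The Cartan embedding $V(\lambda+\nu)\to V(\lambda)\otimes V(\nu)$ is based. In particular it sends $\eta_{w(\lambda+\nu)}$ to $\eta_{w\lambda}\otimes\eta_{w\nu}$.

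**(C3)** [L1, 25.2.1; L2] The map $x\mapsto x(\eta_{-\mu}\otimes\eta_\lambda)$ is a based surjection from the modified algebra $\dot U$ onto $V(-\mu)\otimes V(\lambda)$. The functionals dual to the canonical basis of $\dot U$ form a basis $\mathcal B$ of a $\Lambda$-algebra $\mathbf O$, which specializes to $R_q[G]$ and to $\mathbb C[G]$. This algebra is the sum of its based submodules $(V(-\mu)\otimes V(\lambda))^*$.

**(C4)** [K1, §§3–4; K2, §8.2] The Demazure modules $V^\pm(\xi)$ are based submodules of $V(\xi)$.

Give the matrix coefficient $x\mapsto m^*(xn)$ the degree $(\operatorname{wt}m,\operatorname{wt}n)$. Then $\mathbf O$ is a based algebra. To see this, note that its bar map is $\bar g(x)=\overline{g(\bar x)}$. Let $\bar\Delta$ be the bar conjugate of $\Delta$, and let $\Pi(m\otimes n)=v^{(\operatorname{wt}m,\operatorname{wt}n)}m\otimes n$. One checks on $E_i$ and $F_i$ that $\bar\Delta=\Pi^{-1}\Delta^{\rm op}\Pi$, and this gives (1).

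Matrix coefficients against $\eta_\lambda$ and against $\eta_{-\mu}$ give based subalgebras
$$\mathbf R=\bigoplus_\lambda V(\lambda)^*,\qquad\mathbf R^-=\bigoplus_\mu V(-\mu)^*,\qquad\text{with }\ \mathbf O=\mathbf R^-\mathbf R.$$
Let $c_w^\lambda=\eta_{w\lambda}^*\in\mathbf R$ and $e_y^\mu=\eta_{-y\mu}^*\in\mathbf R^-$. By (C2), they are multiplicative in $\lambda$ and $\mu$. By (C4), we have based ideals
$$\mathfrak a_w=\bigoplus_\lambda V^+(w\lambda)^\perp,\qquad\mathfrak a^u=\bigoplus_\lambda V^-(u\lambda)^\perp,\qquad\mathfrak a_y^-=\bigoplus_\mu V^-(-y\mu)^\perp.$$
The first two are ideals of $\mathbf R$, and the third is an ideal of $\mathbf R^-$.

**Lemma 3.**

(a) *$\mathbf O\mathfrak a_w$ and $\mathfrak a_y^-\mathbf O$ are based two-sided ideals of $\mathbf O$.*

(b) *For $b\in\mathcal B$, each of $bc_w^\nu\bmod\mathbf O\mathfrak a_w$ and $e_y^\nu b\bmod\mathfrak a_y^-\mathbf O$ is a basis element or $0$. If $b\in\mathbf R$, the same holds for $bc_w^\nu\bmod\mathfrak a_w$ and $c_u^\nu b\bmod\mathfrak a^u$.*

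(c) *A product of two basis elements of $\mathbf R$ is congruent to a basis element or to $0$ modulo $v^{-1}\mathbb Z[v^{-1}]\mathcal B$.*

Part (b) extends a multiplicative property known for quantum unipotent groups; see [Ca, KO].

*Proof.* (a) Let $N'\subseteq N$ be based and $U^+$-stable. Then $M\otimes N'$ is $\Psi$-stable. For a basis vector $n\in N'$, the image of $m\diamond n$ in $M\otimes(N/N')$ is $\Psi$-invariant and has coefficients in $v^{-1}\mathbb Z[v^{-1}]$. Since $\Psi$ is unitriangular, this image is zero. So $M\otimes N'$ is spanned by the $m\diamond n$ with $n\in N'$.

It follows that the left ideal
$$\mathbf O\mathfrak a_w=\mathbf R^-\mathfrak a_w=\sum_{\mu,\lambda}\big(V(-\mu)\otimes V^+(w\lambda)\big)^\perp$$
is based. It is therefore bar-stable, hence two-sided by (1). For $\mathfrak a_y^-\mathbf O$, use a $U^-$-stable submodule of the first tensor factor.

(b) Let $b=m_0^*$, where $m_0$ is a canonical basis vector of $M=V(-\mu)\otimes V(\lambda)$. Consider
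$$p=1\otimes\eta_{w\nu}^*:\ M\otimes V^+(w\nu)\to M.$$
Since $w\nu$ is the lowest weight of $V^+(w\nu)$, we have $p\,\Theta_\gamma=0$ for $\gamma>0$. So $p$ commutes with the bar involutions. By (C1), $p(m\diamond n)$ equals $m$ if $n=\eta_{w\nu}$, and equals $0$ otherwise.

The based embedding $\iota:V(-\mu)\otimes V(\lambda+\nu)\to M\otimes V(\nu)$ maps $V(-\mu)\otimes V^+(w(\lambda+\nu))$ into $M\otimes V^+(w\nu)$. On the former submodule, the functional $bc_w^\nu$ equals $m_0^*\circ p\circ\iota$. There it takes the value $1$ on at most one basis vector and vanishes on the others. This proves the first assertion. The case $\mu=0$ gives the third.

The other two assertions follow in the same way, using $\eta_\xi^*\otimes1:V^-(\xi)\otimes M\to M$ with $\xi=-y\nu$ or $\xi=u\nu$.

(c) Multiplication in $\mathbf R$ is the transpose of the Cartan embedding. Apply (C1) and (C2). ∎

## 4. The group

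We verify (P1)–(P3) for $\mathbf A=\mathbf O$. For $\sigma=(y,w)$, put $\mathfrak k_\sigma=\mathfrak a_y^-\mathbf O+\mathbf O\mathfrak a_w$.

At $q=1$ this is the ideal of the scheme-theoretic preimage $G_\sigma$ of
$$\overline{B_-yB_-}/B_-\times\overline{BwB}/B$$
under the map $G\to G/B_-\times G/B$. That map is a $T$-torsor over an open subset, and Schubert varieties are normal. So $G_\sigma$ is a normal irreducible variety.

Since $\mathbb C[G_\sigma]$ is a domain, Lemma 3 shows that the $e_y^\lambda$ are left factors and the $c_w^\lambda$ are right factors of $\mathbf O/\mathfrak k_\sigma$. Let $\mathbf A^\sigma$ be the localization at these elements, so that $e_y^\lambda$ and $c_w^\lambda$ are defined for all $\lambda\in P$. Then $A_1^\sigma$ is the coordinate ring of the double Bruhat cell $B_-yB_-\cap BwB$.

Write $\ell\in L_\sigma$ as $2\lambda+\mu$, where $\lambda$ involves only the fundamental weights $\omega_i$ with $i\in\operatorname{supp}\sigma$, and $\mu$ involves only the others. Put
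$$z^\ell=z_\sigma^\ell=e_y^{-\lambda}c_w^{\lambda+\mu}.$$
This is a frozen element of degree $(w\ell,\ell)$.

For $x$ of degree $(\beta,\delta)$, (2) gives $z^\ell x=v^{-(\mu,\delta-\beta)}xz^\ell$. In $\mathbf A^\sigma$, the difference $\delta-\beta$ involves only simple roots indexed by $\operatorname{supp}\sigma$. So $z^\ell$ is central. It follows that $z^\ell z^{\ell'}=z^{\ell+\ell'}$.

**The case $q\ne1$.** Here (P1) and (P2) are theorems of Joseph and Hodges–Levasseur–Toro [J, HLT]; see [FY, §2.3] for this formulation. Yakimov [Y3, Theorem 1.1] proved that $Z_q^\sigma$ is spanned by the $z^\ell$, which gives (P3). These results are stated there for simple $G$, and they pass to products by taking tensor products.

**The case $q=1$.** Here (P1) follows from the Bruhat decompositions. Property (P2) holds because each double Bruhat cell is a single $T$-orbit of symplectic leaves [HL, KZ].

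For (P3), let $z\ne0$ be Poisson central of degree $(\beta,\delta)$. Its brackets with the $c_w^\lambda$ and $e_y^\lambda$ vanish, so (2) gives $\beta=w\delta=y\delta$. Then $e_y^{-\delta}c_w^\delta$ is Poisson central of the same degree as $z^2$. By Lemma 1 it is a square.

Choose reduced words $w=s_{i_1}\cdots s_{i_n}$ and $y=s_{j_1}\cdots s_{j_m}$, and let $x_{\pm i}$ be the simple root subgroups. For nonzero $t_k,t_k'$, the point
$$x_{-i_1}(t_1)\cdots x_{-i_n}(t_n)\,x_{j_1}(t_1')\cdots x_{j_m}(t_m')$$
lies in the double Bruhat cell. At this point $e_y^{-\delta}c_w^\delta$ takes the value
$$\prod_kt_k^{\langle\delta,\,s_{i_n}\cdots s_{i_{k+1}}\alpha_{i_k}^\vee\rangle}\ \prod_k(t_k')^{-\langle\delta,\,s_{j_m}\cdots s_{j_{k+1}}\alpha_{j_k}^\vee\rangle}.$$
All exponents must be even. The coroots that appear span the same lattice as the $\alpha_i^\vee$ with $i\in\operatorname{supp}\sigma$. So $\delta\in L_\sigma$, and $z\in\mathbb Cz^\delta$ by Lemma 1. This proves (P3).

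## 5. Schubert cells and flag varieties

### 5.1. The strata

The $c_w^\lambda$ are right factors of $\mathbf R/\mathfrak a_w$. Let $\mathbf S_w$ be the localization at them. For $u\le w$, let $\mathbf S_{u,w}$ be its quotient by the based ideal generated by $\mathfrak a^u$.

For any of our algebras $\mathbf S$ and any $\Gamma\subseteq P$, let $\mathbf S(\Gamma)$ be the sum of the components of degree $(\beta,\delta)$ with $\delta\in\Gamma$. Put $\Gamma_I=\bigoplus_{i\notin I}\mathbb Z\omega_i$.

At $q=1$, the algebra $\mathbf C_{u,w}=\mathbf S_{u,w}(0)$ is the coordinate ring of the scheme $(BwB/B)\cap(\overline{B_-uB}/B)$. This scheme is reduced, irreducible and normal [Br]. So by Lemma 3 the $c_u^\lambda$ are left factors of $\mathbf S_{u,w}$. Let $\hat{\mathbf S}_{u,w}$ be the localization at them, and put $\hat{\mathbf C}_{u,w}=\hat{\mathbf S}_{u,w}(0)$. At $q=1$, the latter is the coordinate ring of the open Richardson variety $(BwB\cap B_-uB)/B$.

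For $\lambda\in P$, put $d^\lambda=c_u^\lambda c_w^{-\lambda}$. These elements are frozen, of degree $((u-w)\lambda,0)$, and $d^\lambda d^\mu\doteq d^{\lambda+\mu}$. For $x$ of degree $(\beta,\delta)$, (2) gives
$$d^\lambda x=v^{2(\lambda,\delta)-((u+w)\lambda,\beta)}\,x\,d^\lambda.\tag{4}$$

We use two known results for $q\ne1$.

**(R1)** [Go; Y2; see also FY, §3.2] The algebra $S_w(0)_q$ is $U_q[w]$ or its opposite, depending on conventions. It is noetherian. Its graded primes are the kernels of the maps to $(C_{u,w})_q$, $u\le w$. They are completely prime, and inclusion among them is the Bruhat order on $u$.

**(R2)** [J, §9.1; Y1, Theorems 3.2 and 3.6, Proposition 3.3, Remark 3.9] The algebra $R_q[G/P_I]=R(\Gamma_I)_q$ is noetherian. Suppose that a prime does not contain the sum of the components with $\langle\delta,\alpha_i^\vee\rangle>0$ for all $i\notin I$. Then, for some $w\in W^I$, it contains $\mathfrak a_w(\Gamma_I)$ and none of the $c_w^\lambda$ with $\lambda\in\Gamma_I$ dominant. For each $w\in W^I$, the corresponding localized quotient is $S_w(\Gamma_I)_q$.

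The statements about primes and localizations also hold for $q=1$. They follow from the Bruhat decomposition and the fact that each open Richardson variety is a single $T$-orbit of leaves [GY].

We now define the data for Proposition 2.

* In case (S), take $\mathbf A=\mathbf S_w(0)$. The indices $\sigma$ are the elements $u\le w$, and we put $\Gamma=0$.
* In case (F), take $\mathbf A=\mathbf R(\Gamma_I)$. The indices are the triples $\sigma=(I',u,w)$ with $I'\supseteq I$, $w\in W^{I'}$ and $u\le w$, and we put $\Gamma=\Gamma_{I'}$.

In both cases $\mathbf A^\sigma=\hat{\mathbf S}_{u,w}(\Gamma)$. The map $\pi_\sigma$ kills the components with $\delta\notin\Gamma$ and is the natural map on the others.

We check (P1). A prime excluded in (R2) contains, for some $i\notin I$, the ideal spanned by the components with $\langle\delta,\alpha_i^\vee\rangle>0$. It therefore comes from $R(\Gamma_{I\cup\{i\}})_q$. By induction, every prime of $A_q$ comes from a prime $J$ of some $S_w(\Gamma)_q$.

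The $c_w^\delta$ are units satisfying (2), so graded ideals of $S_w(\Gamma)_q$ correspond to graded ideals of $S_w(0)_q$. The largest graded ideal in $J$ is prime. By (R1) it is the kernel of the map to some $S_{u,w}(\Gamma)_q$. So $J$ contains none of the $d^\lambda$ with $\lambda$ dominant, and it comes from $A_q^\sigma$. Conversely, primes contract to primes under quotients and Ore localizations of noetherian rings. This proves (P1).

For $u'>u$ and regular dominant $\lambda$ we have $c_u^\lambda\in\mathfrak a^{u'}$. Together with (R1), this proves (P2).

### 5.2. Square roots

For (P3) we must allow central elements that are only square roots of monomials in the $c_u^\lambda$ and $c_w^\lambda$. We show that such roots are frozen, and that their existence does not depend on $q$.

**Lemma 4.** *Let $\mathbf A$ be a based algebra with $A_1$ a domain, and let $r\in\mathcal B$. If $r^2x=v^kxr^2$, then $rx=v^{k/2}xr$.*

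*Proof.* Adjoin $v^{1/2}$. The element $h=rx-v^{k/2}xr$ satisfies $rh+v^{k/2}hr=0$. If $h\ne0$, divide it by the largest possible power of $v^{1/2}-1$ and put $v^{1/2}=1$. We obtain $h_0\neq0$ with $2rh_0=0$ in $A_1$, a contradiction. ∎

**Proposition 5.** *Let $\lambda\in P$. Suppose that, for some parameter $q$, the element $d^\lambda$ is the square of a homogeneous element of $(\hat C_{u,w})_q$. Then $d^\lambda\doteq r^2$ for a frozen element $r$ of $\hat{\mathbf C}_{u,w}$.*

*Proof.* By (4), both the hypothesis and the conclusion depend only on $\lambda$ modulo $2P$. We use induction on the length of $w$, following Deodhar's recursion for Richardson varieties [De]. For $w=1$ we have $d^\lambda=1$.

Choose $s=s_i$ with $w'=ws<w$, and put $u'=\min(u,us)$. Then $u'\le w'$. Write $\mathbf C,\hat{\mathbf C},d$ for the objects attached to $(u,w)$, and $\mathbf C',\hat{\mathbf C}',d'$ for those attached to $(u',w')$.

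For $\mu\in\Gamma_{\{i\}}$ we have $w\mu=w'\mu$. Since $w'\in W^{\{i\}}$, the last statement of (R2) gives a based inclusion $\mathbf S_{w'}(0)\subseteq\mathbf S_w(0)$. At $q=1$ it is the pullback by the projection $BwB/B\to Bw'B/B$ along the fibres of the $\mathbb P^1$-bundle $G/B\to G/P_{\{i\}}$.

**Case 1: $us<u$.** The projection restricts to an isomorphism between the open Richardson varieties of $(u,w)$ and $(u',w')$ [De]. Hence $\mathbf C'\subseteq\mathbf C$, and $\hat C_1'=\hat C_1$ as graded Poisson algebras.

Let $\mu$ be dominant. By (4), $d'^{\mu}/d^{s\mu}$ is Poisson central of degree zero at $q=1$, so it is a scalar. Both $d'^\mu$ and $d^{s\mu}$ are basis elements of $\hat{\mathbf C}$, so they are equal.

We obtain a map $\hat{\mathbf C}'\to\hat{\mathbf C}$ that sends basis elements to basis elements up to powers of $v$. It is bijective at $q=1$, so it is an isomorphism. Since $d^\lambda\doteq d'^{s\lambda}$, the induction hypothesis applies.

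**Case 2: $us>u$.** Now $u'=u$. Put $\omega=\omega_i$, $a=c_{w'}^\omega$ and $c=c_w^\omega$. In $\mathbf R/\mathfrak a_w$, invert only the $c_w^\mu$ with $\mu\in\Gamma_{\{i\}}$ dominant, and then divide by the ideal generated by $\mathfrak a^u$. Let $\mathbf D_k$ be the part of the result with $\delta=k\omega$.

Both $\overline{BwB}/B$ and $\overline{B_-uB}/B$ are unions of fibres of the $\mathbb P^1$-bundle. The part of their intersection where the inverted elements do not vanish is a $\mathbb P^1$-bundle over $\operatorname{Spec}C_1'$. The sections $a,c$ are homogeneous coordinates on each of its fibres. So at $q=1$, the algebra $\bigoplus_{k\ge0}\mathbf D_k$ is the polynomial ring $C_1'[a,c]$.

All the natural maps here are based. Checking at $q=1$, we find that $\mathbf D_k$ embeds in $\mathbf S_{u,w}$, that $\mathbf D_0=\mathbf C'$, and that $\mathbf C=\bigcup_k\mathbf D_kc^{-k}$. We also get exact sequences
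$$0\to\mathbf D_{k-1}c\to\mathbf D_k\to\mathbf S_{u,w'}(k\omega)\to0\qquad(\mathbf D_{-1}=0).\tag{5}$$

*Step 1: the hypothesis descends to $(u,w')$.* Changing $\lambda$ modulo $2P$, we may assume that $\lambda$ is dominant and that $d^\lambda=x^2$ with $x\in C_q$. Write $\lambda=\mu+n\omega$ with $\mu\in\Gamma_{\{i\}}$. Write $x=x_0c^{-k}$ with $x_0\in(D_k)_q$ and $k$ minimal.

Then $x_0^2c^n$ is proportional to $c_u^\lambda c_w^{-\mu}c^{2k}$. In the domain $(S_{u,w'})_q$, the element $c$ maps to zero, while $x_0^2$ and $c_u^\lambda c_w^{-\mu}$ do not. Cancelling powers of $c$ shows that $n=2k$. It also shows that $d'^\lambda$ is proportional to $(x_0a^{-k})^2$ in $C_q'$.

Since $n$ is even, we may replace $\lambda$ by $\mu$. So from now on $\lambda$ is dominant and $(\lambda,\alpha_i)=0$. By induction, $d^\lambda=d'^\lambda\doteq r^2$ with $r$ frozen in $\hat{\mathbf C}'$. The ring $C_1'$ is normal, so $r\in C_1'$. As $r$ is a basis element, it lies in $\mathbf C'$ and is frozen there. It remains to show that $r$ is frozen in $\mathbf C$, since then it is frozen in $\hat{\mathbf C}$.

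*Step 2: a standard basis of $\mathbf C$.* Let $\mathcal B'$ be the basis of $\mathbf C'$, and let $\mathcal L$ be the $\mathbb Z[v^{-1}]$-span of the basis of $\mathbf C$.

In (5), the elements $b'a^k$ with $b'\in\mathcal B'$ map bijectively onto the basis of $\mathbf S_{u,w'}(k\omega)$. The denominators $c_w^\mu=c_{w'}^\mu$ of $b'$ commute with $a$, so Lemma 3(c) applies to $b'a^k$. Hence $b'a^k$ equals the corresponding basis element of $\mathbf D_k$ plus a $v^{-1}\mathbb Z[v^{-1}]$-combination of basis elements of $\mathbf D_{k-1}c$.

By induction on $k$, the elements
$$b'a^kc^{-k}\qquad(b'\in\mathcal B',\ k\ge0)\tag{6}$$
form a $\mathbb Z[v^{-1}]$-basis of $\mathcal L$. Modulo $v^{-1}\mathcal L$ they coincide with the basis of $\mathbf C$.

*Step 3: bar invariance.* Adjoin $v^{1/2}$. For $x\in\mathbf C$ of degree $(\beta,0)$, put
$$\theta(x)=v^{(w\lambda,\beta)/2}\,rx.$$
By (4) and Lemma 4, $rx=v^{-((u+w)\lambda,\beta)/2}xr$. Also $\kappa(r,x)=-((u-w)\lambda,\beta)/2$. With (1), these give $\overline{\theta(x)}=\theta(\bar x)$. Since $r$ is frozen in $\mathbf C'$, it follows that $\theta(\mathcal B')\subseteq\mathcal B'$.

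The element $a^kc^{-k}$ has degree $(-kw\alpha_i,0)$, and $(w\lambda,w\alpha_i)=0$. Therefore
$$\theta(b'a^kc^{-k})=\theta(b')a^kc^{-k}.$$
So $\theta$ maps the set (6) into itself, and hence preserves $\mathcal L$. For a basis element $b$ of $\mathbf C$, the element $\theta(b)$ is then bar-invariant and congruent to a basis element modulo $v^{-1}\mathcal L$. It must equal that basis element. Thus $r$ is frozen in $\mathbf C$. ∎

### 5.3. Proof of (P3)

Let $z\ne0$ be central in $A_q^\sigma$, of degree $(\beta,\delta)$. It commutes with all the $d^\lambda$, and with the $c_w^\lambda$ for $\lambda\in\Gamma$. By (4) and (2),
$$2\delta=u^{-1}\beta+w^{-1}\beta,\qquad(\delta-w^{-1}\beta,\ \Gamma)=0.$$
Put $\lambda=u^{-1}\beta$ and
$$m=d^\lambda c_w^{2\delta}=c_u^{u^{-1}\beta}c_w^{w^{-1}\beta}.$$
This element has degree $(2\beta,2\delta)$. For $x\in\mathbf A^\sigma$ of degree $(\beta',\delta')$, (2) gives
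$$mx=v^{2(\delta-w^{-1}\beta,\,\delta')}xm=xm.$$
By Lemma 1, $m$ is proportional to $z^2$. So $d^\lambda$ is proportional to $(zc_w^{-\delta})^2$.

Proposition 5 now gives a frozen element $r$ with $r^2\doteq d^\lambda$. The element $rc_w^\delta$ is frozen in $\mathbf A^\sigma$, and its square is $m$ up to a power of $v$. By Lemma 4 it is central. It has the same degree as $z$, so $z$ is a scalar multiple of it. This proves (P3).

## 6. Proofs of the theorems

### Proof of Theorem A

Sections 4 and 5 verify the hypotheses of Proposition 2. This gives the homeomorphism of prime spectra. It is equivariant because $\Phi$ preserves degrees.

The algebras are noetherian, of countable dimension over $\mathbb C$, and have finitely many graded primes. The Dixmier–Moeglin equivalence [BG1, II.8.4] and its Poisson version [G1] therefore apply. They identify the primitive ideals and the Poisson primitive ideals with the locally closed points of the two spectra. So $\Phi$ matches them.

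Finally, the leaves of $G$ are Zariski locally closed [KZ]. Hence they are the fibres of the map that sends a point to the largest Poisson ideal vanishing at it [BGo, Proposition 3.6]. By [G1], this is a topological quotient map from $G$ onto the Poisson primitive spectrum. ∎

### Proof of Theorem B

In all three cases, put $\mathfrak k_\sigma=\ker\pi_\sigma$ and $J_\sigma(\mathfrak p)=\pi_\sigma^{-1}(\mathfrak pA_q^\sigma)$ for $\mathfrak p\in\operatorname{Spec}Z_q^\sigma$. By (P2), $\mathfrak k_\sigma$ is the largest graded ideal in $J_\sigma(\mathfrak p)$. So an inclusion $J_\sigma(\mathfrak p)\subseteq J_\tau(\mathfrak p')$ forces $\mathfrak k_\sigma\subseteq\mathfrak k_\tau$. In case (G) this means $\tau\le\sigma$.

Assume that $\mathfrak k_\sigma\subseteq\mathfrak k_\tau$. The algebra $A_q^\sigma$ is obtained from $A_q/\mathfrak k_\sigma$ by inverting homogeneous elements. By (P2), $Z_q^\sigma$ is also the centre of the full graded ring of fractions, which is the ring used in [BG2].

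Brown and Goodearl define the algebra
$$Z_{\sigma\tau}=\{z\in Z_q^\sigma:\ zx\in A_q/\mathfrak k_\sigma\text{ for some homogeneous }x\in A_q\setminus\mathfrak k_\tau\}$$
and the homomorphism $f:Z_{\sigma\tau}\to Z_q^\tau$ given by $f(z)=\pi_\tau(zx)\pi_\tau(x)^{-1}$. By the proof of [BG2, Proposition 4.1], their conjecture is equivalent to
$$J_\sigma(\mathfrak p)\subseteq J_\tau(\mathfrak p')\iff f(\mathfrak p\cap Z_{\sigma\tau})\subseteq\mathfrak p'.\tag{7}$$

Suppose that the left side holds, and let $z\in\mathfrak p\cap Z_{\sigma\tau}$, with $x$ as above. Then $f(z)\pi_\tau(x)\in\mathfrak p'A_q^\tau$. Since $\pi_\tau(x)$ generates the unit ideal, $f(z)\in\mathfrak p'$.

Conversely, suppose that the right side holds. By Lemma 1 and (P3), the central frozen elements of $\mathbf A^\sigma$ form a group up to powers of $v$, and this group permutes the basis up to powers of $v$. Thus $A_q^\sigma=\bigoplus Z_q^\sigma b$, where $b$ runs over orbit representatives. Both $\mathfrak pA_q^\sigma$ and the based subspace $A_q/\mathfrak k_\sigma$ respect this decomposition. So $J_\sigma(\mathfrak p)/\mathfrak k_\sigma$ is spanned by elements $h$ that are each supported on a single orbit.

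If $\pi_\tau(h)\ne0$, that orbit contains a basis element $b$ of $A_q/\mathfrak k_\sigma$ outside $\mathfrak k_\tau$. Then $h=zb$ with $z\in\mathfrak p\cap Z_{\sigma\tau}$, and so
$$\pi_\tau(h)=f(z)\pi_\tau(b)\in\mathfrak p'A_q^\tau.$$
This proves (7).

It remains to compute $Z_{\sigma\tau}$ and $f$ in case (G). The algebra $Z_{\sigma\tau}$ is graded, so it is spanned by the $z^\ell$ that it contains. Since $z^\ell$ is frozen, it lies in $Z_{\sigma\tau}$ exactly when $z^\ell b\in A_q/\mathfrak k_\sigma$ for some basis element $b\notin\mathfrak k_\tau$. In that case $f(z^\ell)=0$ exactly when $z^\ell b\in\mathfrak k_\tau$.

Both conditions are independent of $q$. At $q=1$, the first says that the rational function $z^\ell$ on $G_\sigma$ is regular at the generic point of $G_\tau$. The second says that it vanishes there.

By Chevalley's formula, the divisor of $c_w^\lambda$ on the Schubert variety of $w$ is
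$$\sum_{ws_\gamma\lessdot w}\langle\lambda,\gamma^\vee\rangle\,\big[\overline{Bws_\gamma B}/B\big],$$
and there is the same formula for $e_y^\lambda$. Pulling back to $G_\sigma$ gives
$$\operatorname{div}z^\ell=\tfrac12\sum_{ws_\gamma\lessdot w}\langle\ell,\gamma^\vee\rangle\,[G_{(y,ws_\gamma)}]-\tfrac12\sum_{ys_\gamma\lessdot y}\langle\ell,\gamma^\vee\rangle\,[G_{(ys_\gamma,w)}].$$
A divisor $G_\rho$ contains $G_\tau$ exactly when $\rho\ge\tau$. Since $G_\sigma$ is normal, $z^\ell$ is regular at the generic point of $G_\tau$ exactly when $\ell\in M_{\sigma\tau}$. It is a unit there exactly when $\pm\ell\in M_{\sigma\tau}$.

In the latter case, $f(z_\sigma^\ell)$ is a nonzero central element of the same degree as $z_\sigma^\ell$. So $\ell\in L_\tau$, and $f(z_\sigma^\ell)$ is a scalar multiple of $z_\tau^\ell$. By (3), both $z_\sigma^\ell b$ and $z_\tau^\ell b$ equal $q^{-\kappa(z^\ell,b)/2}$ times a basis element. Hence the scalar is $1$. ∎

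### Proof of Theorem C

By its definition in [Y1, Y2], $\mathcal I_{w,u}^I$ is the specialization of the based ideal $\ker\pi_{(I,u,w)}$. Inclusions between based ideals depend neither on $q$ nor on the ground field.

At $q=1$, this is the multihomogeneous ideal of the closure of the image of $(BwB\cap B_-uB)/B$ in $G/P_I$. By the theorem of Goodearl–Yakimov and Rietsch ([GY]; see also [Y1, §1]), the closure for $(w,u)$ contains the closure for $(w',u')$ exactly when $w\ge w'z$ and $u\le u'z$ for some $z\in W_I$.

The ideal $\mathcal I_{w,u}^\lambda$ is the specialization of the intersection of $\ker\pi_{(I,u,w)}$ with the based subalgebra $\bigoplus_{n\ge0}\mathbf R(n\lambda)$. At $q=1$ it is the ideal of the same variety in the projective embedding defined by $\lambda$. So the same argument applies. ∎
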